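\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Brownian last passage times, noise sensitivity and chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Brownian motions defining a last passage time across $n$ lines are perturbed by running the Ornstein--Uhlenbeck flow for a time $s$. It is shown that the passage time decorrelates if and only if $sn^{1/3}\to\infty$, as conjectured by Ganguly and Hammond. The exponents governing the decay of the correlation, and of the overlap between geodesics, are also determined.
\end{abstract}

\section{Introduction}

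Let $\omega=(B_1,\ldots,B_n)$ be a family of independent standard Brownian motions. The last passage time
\begin{equation}\label{G}
G=\max_{0=t_0\le t_1\le\ldots\le t_n=n}\ \sum_{i=1}^n\bigl\{B_i(t_i)-B_i(t_{i-1})\bigr\}
\end{equation}
has the law of the largest eigenvalue, at time $n$, of an $n\times n$ Hermitian Brownian motion. This was discovered by Baryshnikov \cite{bar} and by Gravner, Tracy and Widom \cite{gtw}. O'Connell and Yor \cite{oy2} explained it by means of queues, and Warren \cite{war} by reflecting interlaced Brownian motions off one another.

Both random variables are functions of Gaussian noise, and following Dyson \cite{dyson} we may let that noise evolve as a stationary Ornstein--Uhlenbeck process. For the matrix the outcome is well understood. At time $s=\tau n^{-1/3}$ the largest eigenvalue is described in the limit by the Airy process at time $\tau$, whose correlation decays like $\tau^{-2}$, see Pr\"ahofer and Spohn \cite{ps} and Widom \cite{wid}. The identity in law does not say what happens to $G$.

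To make the question precise, take an independent copy $\tilde\omega$ of $\omega$ and put
\begin{equation}\label{ou}
\omega^s=e^{-s}\omega+\sqrt{1-e^{-2s}}\,\tilde\omega,\qquad \tau=sn^{1/3}.
\end{equation}
The maximiser in \eqref{G} is called the geodesic, and is thought of as a path that follows line $i$ during $[t_{i-1},t_i]$. Let $\rho_n(s)$ be the correlation coefficient of $G(\omega)$ and $G(\omega^s)$. Let $\theta_n(s)$ be the expected fraction of $[0,n]$ during which the two geodesics follow the same line. These are related by the formula, see Chatterjee \cite{cha},
\begin{equation}\label{chat}
\rho_n(s)\Var G=n\int_s^\infty e^{-u}\theta_n(u)\,du .
\end{equation}
Since $\Var G$ is of order $n^{2/3}$ and $\theta_n$ is decreasing, it follows that $\rho_n\to1$ when $\tau\to0$, and that $\theta_n\le C/\tau$ for $s\le1$. The last bound just fails to be integrable, and so gives no decay of $\rho_n$.

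Ganguly and Hammond \cite{gh} proved that the overlap remains macroscopic when $s$ is below $n^{-1/3}$ by a subpolynomial factor, and conjectured that $G$ itself decorrelates as soon as $\tau\to\infty$. Related results on the overlap are given by Ahlberg, Deijfen and Sfragara \cite{ads}, and the physical picture is described by da Silveira and Bouchaud \cite{dsb}. Noise sensitivity in the sense of Benjamini, Kalai and Schramm \cite{bks} has been established for geometric last passage percolation by Ahlberg, Hillairet and Simenhaus \cite{ahs}, and Himwich and Parekh \cite{hp} have shown that the scaling limit is a black noise. To my knowledge no earlier result reaches the scale $n^{-1/3}$.

In this paper the conjecture is proved and the rates of decay are found. We show, see Theorem \ref{main}, that {\em as $\tau\to\infty$, uniformly in $n$ and in $s\le1$,}
\begin{equation}\label{result}
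\rho_n(s)=\tau^{-1+o(1)},\qquad \theta_n(s)=\tau^{-2+o(1)},
\end{equation}
{\em and both quantities stay bounded away from zero while $\tau$ is bounded.} Thus the passage time and the eigenvalue lose their memory on the same time scale, but with different exponents. A consequence, Proposition \ref{land}, is that $\omega$ and $\omega^s$ give rise to independent directed landscapes exactly when $\tau\to\infty$.

The proof compares weak noise on a block of lines with occasional complete resampling of the block, allowing arbitrary noise elsewhere. This strategy is borrowed from the work of Garban, Pete and Schramm \cite{gps} on critical percolation, see also Tassion and Vanneuville \cite{tv}. Here the comparison rests on the following observation. The two geodesics are conditionally independent given the environment midway between $\omega$ and $\omega^s$, so the probability that they meet is a sum of squares. The midway environment leaves very few places through which a geodesic can cross a block. By the Cauchy--Schwarz inequality, two geodesics that come near one another then have a good chance of overlapping, however unlikely it was that they came near. The scarcity of such places in a fixed environment is familiar from Basu, Hoffman and Sly \cite{bhs}, and the idea of treating a perturbed geodesic as a near-maximiser is from \cite{gh}.

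\section{Passage times and reflected Brownian motions}

Take the $B_i$ to be two-sided. For integer levels $0\le a<b\le n$ and real $x\le y$ let
\[
G(x,a;y,b)=\max_{x=t_a\le\ldots\le t_b=y}\ \sum_{i=a+1}^b\bigl\{B_i(t_i)-B_i(t_{i-1})\bigr\},
\]
which depends on the lines $i\in(a,b]$. The maximiser in \eqref{G} is almost surely unique, and we write it as $t_i=\gamma(i)$. We use the estimate, valid for all $k\ge1$ and $u\ge0$,
\begin{equation}\label{box}
\PP\Bigl(\sup_{|x|,|y-k|\le k^{2/3}/4}\bigl|G(x,0;y,k)-2\sqrt{k(y-x)}\bigr|>uk^{1/3}\Bigr)\le Ce^{-cu^{3/2}}.
\end{equation}
For large $k$ this follows from Theorem 1.3 and Proposition 1.6 of Dauvergne, Ortmann and Vir\'ag \cite{dov} and the tails of the Tracy--Widom law. For bounded $k$ it follows from Gaussian concentration. In particular $\|G-2n\|_4\le Cn^{1/3}$, and since the Tracy--Widom limit is not degenerate, $cn^{2/3}\le\Var G\le Cn^{2/3}$. Here and below $c$ and $C$ are positive absolute constants whose values may change.

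Our estimates involve a parameter $N$, which is not tied to $n$ and is always assumed to exceed a large absolute constant. Put
\[
K=\log^2N,\qquad \Lambda=\exp\{C(\log\log N)^2\},
\]
where the constant in $\Lambda$ may also change. A quantity is {\em negligible} if it is $O(N^{-A})$ for every $A$, uniformly in all other parameters. An event is {\em likely} if its complement has negligible probability. An intersection of $N^C$ likely events is likely. The following two lemmas are routine, and are proved in the last section.

\begin{lemma}\label{shape}
Let $0\le a<b\le n$, $k=b-a$ and $r\ge\max(k,n/N)$. It is likely that for all $x\le y$, with $v=\sqrt{(y-x)/k}$,
\[
|G(x,a;y,b)-2kv|\le\log^2\Bigl(N+\frac{|x-a|+|y-b|}{n^{2/3}}\Bigr)\bigl(r^{1/3}+vk^{1/3}\bigr).
\]
\end{lemma}

\begin{lemma}\label{straight}
Let $0\le a\le n$ and $r\ge\max(1,n/N)$. It is likely that $|\gamma(b)-\gamma(a)-(b-a)|\le K^5r^{2/3}$ for all levels $b$ with $|b-a|\le r$.
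\end{lemma}

Next we compare increments of passage times with those of Brownian motion. Paths are considered up to additive constants. The result of reflecting $B$ upwards off $Y$ is
\[
R(Y,B)(t)=\sup_{u\le t}\{Y(u)+B(t)-B(u)\}=B(t)+S(t),
\]
where $S(t)=\sup_{u\le t}X(u)$ and $X=Y-B$. Suppose that $Y$ and $B$ are independent Brownian motions with drifts $\lambda>\mu$. The Brownian form of Burke's theorem, see O'Connell and Yor \cite{oy1}, states that $B+S$ and $Y-S$ are independent Brownian motions with drifts $\lambda$ and $\mu$, and that their increments before time $t$ are independent of the gap $q(t)=S(t)-X(t)$. The gap is a stationary reflected Brownian motion, exponentially distributed with rate $\lambda-\mu$.

The next proposition combines the jointly stationary pair of Sepp\"al\"ainen and Sorensen \cite{ss} with the comparison method of Cator and Pimentel \cite{cp}. Write $G_\ell(x,u)=G(x,0;\ell+u,\ell)$.

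\begin{proposition}\label{compare}
Let $\ell\ge K^{29}$ and $\lambda_\pm=1\pm K^7\ell^{-1/3}$. From the lines $(0,\ell]$ and some independent randomness one can construct Brownian motions $W_\pm$ with drifts $\lambda_\pm$, and a gap process $q$ with rate $\lambda_+-\lambda_-$, such that:
\begin{description}
\item[(a)] $W_+-W_-$ is constant on every interval on which $q>0$;
\item[(b)] for each $u$, the increments of $W_+$ to the left of $u$, the variable $q(u)$, and the increments of $W_-$ to the right of $u$ are independent;
\item[(c)] it is likely that for all $x$ and $u\le u'$ in $[-K^6\ell^{2/3},K^6\ell^{2/3}]$,
\[
W_-(u')-W_-(u)\le G_\ell(x,u')-G_\ell(x,u)\le W_+(u')-W_+(u).
\]
\end{description}
\end{proposition}

\begin{proof}
Consider a pair of the form $(Y,R(Y',Y))$, where $Y$ and $Y'$ are independent Brownian motions with drifts $\lambda_-$ and $\lambda_+$. This form is preserved when an independent driftless $B$ is reflected off both members. Indeed, with $X=Y-B$ and $S$ as above,
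\[
\max_{[x,y]}X=S(x)+S(y)+\max_{[x,y]}(X-2S).
\]
This is clear if $S(y)=S(x)$, and otherwise the two maxima equal $S(y)$ and $-S(x)$. It says that the two lines $(Y,B)$ and the two lines $(Y-S,B+S)$ have the same passage times. Hence
\[
R(R(Y',Y),B)=R\bigl(R(Y',Y-S),\,R(Y,B)\bigr).
\]
By Burke's theorem $R(Y,B)$ and $R(Y',Y-S)$ are independent Brownian motions with drifts $\lambda_-$ and $\lambda_+$, as required.

Start from such a pair $(Y_-,Y_+)$, independent of $\omega$, and reflect $B_1,\ldots,B_\ell$ in turn. This gives
\[
W_\pm(u)=\sup_{x\le\ell+u}\{Y_\pm(x)+G_\ell(x,u)\}.
\]
Let $q$ be the gap in the representation of $W_+$ as $W_-$ reflected off an independent Brownian motion. Then (a) is immediate, and (b) follows from Burke's theorem and independence of increments.

For (c) we locate the maximisers. Let $|u|\le K^6\ell^{2/3}$, let $\lambda$ be either drift, and put $x=\ell+u-\ell v^2$ and $\xi=\ell^{1/3}|v-1/\lambda|$. Then $\lambda x+2\ell v$ equals $-\lambda\xi^2\ell^{1/3}$ plus a term not depending on $x$, and $|x|\le C\ell^{2/3}(K^7+\xi^2)$. Apply Lemma \ref{shape} with $n=r=\ell$, together with the likely bound
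\[
|Y_\pm(x)-Y_\pm(0)-\lambda x|\le\log^2(N+\ell^{-2/3}|x|)\,(\ell^{1/3}+|x|^{1/2})\quad\text{for all }x.
\]
These show that $Y_\pm(x)-Y_\pm(0)+G_\ell(x,u)$ differs from $\lambda x+2\ell v$ by at most $C\log^2(N+\xi)(K^{7/2}+\xi)\ell^{1/3}$. So every maximiser has $\xi\le K^3$. Thus the maximisers for $W_+$ exceed $K^6\ell^{2/3}$, and those for $W_-$ are below $-K^6\ell^{2/3}$.

Exchanging crossing paths shows that $G_\ell(x,u')-G_\ell(x,u)$ is non-decreasing in $x$. Evaluating it at a maximiser for $W_+(u)$, and at one for $W_-(u')$, gives (c).
\end{proof}

We will often round positions to a grid. This is justified by the modulus of continuity of Brownian motion: if $N^{-3}\ell^{2/3}\le w\le K^6\ell^{2/3}$, then it is likely that
\begin{equation}\label{osc}
W_\pm(u)-u\ \text{ and }\ q(u)\ \text{ vary by at most }K^{11}\sqrt w
\end{equation}
on every subinterval of length $w$ of $[-K^7\ell^{2/3},K^7\ell^{2/3}]$.

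From now on $s$ in \eqref{ou} may be a vector in $[0,\infty]^n$, with $s_i$ acting on line $i$. Two environments are {\em $\sigma$-close} on a set of lines if they are distributed as $(\omega,\omega^s)$ for some $s$ with $s_i\le\sigma$ on that set.

\begin{lemma}\label{stable}
Let $\ell\ge K^{29}$, and let $\omega,\omega'$ be $\sigma$-close on $(0,\ell]$. It is likely that for all $|x|,|u|\le K^6\ell^{2/3}$ the values of $G_\ell(x,u)$ in the two environments differ by at most $K\sqrt{\sigma\ell}+\ell^{1/3}/N$.
\end{lemma}

\begin{proof}
We use the rotation argument of Maurey and Pisier \cite{pis}. Write $e^{-s_i}=\cos\alpha_i$, so that $\alpha_i^2\le2\sigma$, and interpolate by the environments $\cos(t\alpha_i)B_i+\sin(t\alpha_i)\tilde B_i$, $0\le t\le1$. For fixed $x,u$ the passage time is Lipschitz in $t$. Its derivative is the weight of the current maximising path in the independent environment $\alpha_i\{\cos(t\alpha_i)\tilde B_i-\sin(t\alpha_i)B_i\}$. It is therefore conditionally a centred Gaussian variable of variance at most $4\sigma\ell$.

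By Jensen's inequality the total change $Z$ satisfies $\EE e^{\beta Z}\le e^{2\beta^2\sigma\ell}$ for all real $\beta$, so it is likely that $|Z|\le K\sqrt{\sigma\ell}$. Apply this on a grid of mesh $N^{-3}\ell^{2/3}$. By Proposition \ref{compare}(c), its mirror image for the starting point, and \eqref{osc}, rounding to the grid changes $G_\ell(x,u)-(u-x)$ by at most $K^CN^{-3/2}\ell^{1/3}$ in either environment.
\end{proof}

\section{Where a geodesic can pass}

Fix a level $m$, a position $z$, and integers $r\ge0$ and $\ell\ge\max(2r,K^{30})$ with $[m-\ell,m+\ell]\subset[0,n]$. The lines $(m-\ell,m-r]\cup(m+r,m+\ell]$ form the {\em annulus} of radii $r$ and $\ell$. Put $U=\ell^{2/3}$ and
\[
F_{x,y}(u,v)=G(z-\ell+x,m-\ell;\,z-r+u,m-r)+G(z+r+v,m+r;\,z+\ell+y,m+\ell).
\]
Apply Proposition \ref{compare} to the first term, and after a half turn to the second. We obtain independent triples $(W_\pm,q)$ and $(\hat W_\pm,\hat q)$, the latter being evaluated at $-v$. Define
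\[
H_-(u)=W_-(u)+\hat W_+(-u),\qquad H_+(u)=W_+(u)+\hat W_-(-u).
\]
The increments of $u\mapsto F_{x,y}(u,u)$ lie between those of $H_-$ and $H_+$ in the range covered by the proposition. Say that $u$ is an {\em $h$-peak} if
\[
H_-(u+t)\le H_-(u)+h\quad\text{and}\quad H_+(u-t)\le H_+(u)+h\qquad\text{for }0\le t\le U.
\]
For fixed $u$ the two conditions are independent, a device used by Bal\'azs, Busani and Sepp\"al\"ainen \cite{bbs}. Each concerns a Brownian motion of variance $2$ and drift $-\mu$, where $0<\mu\le3K^7U^{-1/2}$. From the density of its hitting time, such a motion stays below $h$ for a time $t\le U$ with probability at most
\begin{equation}\label{persist}
h(\mu+t^{-1/2})\le K^8h/\sqrt t .
\end{equation}
So a fixed point is an $h$-peak with probability at most $K^{16}h^2/U$.

Let $A(r,\ell)$ be the event that there exist $|x|,|y|\le2K^5\ell^{2/3}$ and $|u|,|v|\le2K^5r^{2/3}$ with
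\begin{equation}\label{arm}
F_{x,y}(u+t,v+t)\le F_{x,y}(u,v)+K^5r^{1/3}\qquad\text{for all }|t|\le U.
\end{equation}
It depends only on the lines of the annulus.

\begin{lemma}\label{annulus}
Suppose $r\ge\max(1,n/N)$. Then $\PP(A(r,\ell))\le K^C(r/\ell)^{2/3}$. If $\omega$ and $\omega^*$ are $\sigma$-close on the annulus, with $\sigma\ell\le3r^{2/3}$, and $\gamma$ is the geodesic of $\omega$, then it is likely that $|\gamma(m)-z|\le r^{2/3}$ implies $\omega^*\in A(r,\ell)$.
\end{lemma}

\begin{proof}
Bound the increments in \eqref{arm} from below by Proposition \ref{compare}(c), and use \eqref{osc} to replace $u$ and $v$ by $0$. Outside an event of negligible probability, $A(r,\ell)$ then implies that $0$ is a $K^Cr^{1/3}$-peak. This proves the first claim.

For the second, choose $x,u,v,y$ to describe the positions of $\gamma$ at the levels $m-\ell,m-r,m+r,m+\ell$. By Lemma \ref{straight} they lie in the required ranges. By Lemma \ref{shape}, translating both ends of the part between levels $m-r$ and $m+r$ by $t$ changes its passage time by at most $K^4r^{1/3}$. Since $\gamma$ is optimal, \eqref{arm} holds in $\omega$ with $K^4$ in place of $K^5$. By Lemma \ref{stable}, passing to $\omega^*$ costs at most a further $CKr^{1/3}$.
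\end{proof}

Short passage times are less affected by the noise than long ones. So by using several annuli we can make the inner radius as small as we wish.

\begin{proposition}\label{multi}
Let $\max(1,n/N)\le r\le\ell$ be integers with $[m-\ell,m+\ell]\subset[0,n]$. There is an event $E=E(m,z;r,\ell)$, depending only on the lines of the annulus, such that
\[
\PP(E)\le\Lambda(r/\ell)^{2/3}.
\]
If $\omega$ and $\omega^*$ are $\ell^{-1/3}$-close on the annulus, then it is likely that $|\gamma(m)-z|\le r^{2/3}$ implies $\omega^*\in E$.
\end{proposition}

\begin{proof}
Put $\ell_0=\ell$ and $\ell_{j+1}=\max\bigl(r,\lfloor\frac12\ell_j^{3/2}\ell^{-1/2}\rfloor\bigr)$, stopping at the first $J$ with $\ell_J<\max(2r,K^{30})$. For $j<J$ we have $2\ell_{j+1}\le\ell_j$ and $\ell^{-1/3}\ell_j\le3\ell_{j+1}^{2/3}$. The ratios $\ell_j/\ell$ decrease doubly exponentially until they reach $r/\ell\ge1/N$, so $J\le C\log\log N$. Let $E$ be the intersection of the independent events $A(\ell_{j+1},\ell_j)$, $j<J$, and apply Lemma \ref{annulus}.
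\end{proof}

Taking $N=n$ would reach the microscopic scale, but would lose a factor depending on $n$. To locate the threshold exactly we need also to know that geodesics which are very close have already merged.

\begin{proposition}\label{merge}
Let $M$ be sufficiently large and $n^{-4/5}\le\delta\le M^{-4}$. Suppose that $n/M^4\le m\le n-n/M^4$, and that $\omega,\omega'$ are $Mn^{-1/3}$-close on the lines within distance $n/M^4$ of $m$. Then their geodesics satisfy
\[
\PP\bigl(n^{-2/15}<|\gamma(m)-\gamma'(m)|\le\delta n^{2/3}\bigr)\le CM^4\delta^{1/25}.
\]
\end{proposition}

\begin{proof}
We may assume $\delta\le M^{-100}$. Put $w=\delta n^{2/3}$ and $w'=\delta^{11/10}n^{2/3}$. It is enough to show that the distance lies in $(w',w]$ with probability at most $M^4\delta^{1/25}$, for we can then sum over those of $\delta,\delta^{11/10},\ldots$ that are at least $n^{-4/5}$. Take
\[
N=\delta^{-2},\qquad T=\lceil n\delta^{6/5}\rceil,\qquad U=T^{2/3},\qquad h^2=Mn^{-1/3}T .
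\]
Then $T\ge\max(K^{30},n/N)$, $w/U\le\delta^{1/5}$, and $U/N\le h^2\le2M\delta^{1/10}w'$.

For a position $z$, construct $H_\pm$ from $\omega$ with radii $0$ and $T$. Let ${\cal B}_z$ be the event that there are two $8Kh$-peaks $u_1,u_2\in[-2U,2U]$ with $w'<u_2-u_1\le w$. We claim that
\begin{equation}\label{bad}
\PP({\cal B}_z)\le K^C\bigl(\sqrt{w/U}+h/\sqrt{w'}\bigr).
\end{equation}

Suppose first that $q(u)$ or $\hat q(-u)$ vanishes for some $u\in[u_1,u_2]$. Round $u_1$ down to a multiple $u_0$ of $w$. By \eqref{osc}, $u_0$ is a $K^C\sqrt w$-peak, and one of $q(u_0),\hat q(-u_0)$ is at most $K^C\sqrt w$. For fixed $u_0$ these two events are independent by Proposition \ref{compare}(b), and their probabilities are at most $K^Cw/U$ and $K^C\sqrt{w/U}$. Summing over the $CU/w$ choices of $u_0$ gives the first term in \eqref{bad}.

Otherwise $H_+-H_-$ is constant on $[u_1,u_2]$, and since $u_2$ is a peak, $H_-(u_2)\ge H_-(u_1)-8Kh$. Round $u_1$ down to a multiple $u_0$ of $h^2$. Then $u_0$ is a $K^Ch$-peak, and $H_-(u_0+t)-H_-(u_0)\ge-K^Ch$ for some $t\in[w',2w]$. Apply \eqref{persist} to the left of $u_0$, then to $[u_0,u_0+w']$, and then, by the strong Markov property, to the interval of length $U/2$ following the first such $t$. For fixed $u_0$ the probability is at most $K^C(h^2/U)(h/\sqrt{w'})$. Summing over $u_0$ proves \eqref{bad}.

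Now suppose that $w'<|\gamma(m)-\gamma'(m)|\le w$, and discard events of negligible probability. By Lemma \ref{straight}, $\gamma(m)$ is within $U$ of one of $K^6(n/T)^{2/3}$ fixed positions $z$. The point $\gamma(m)-z$ maximises one of the functions $F_{x,y}(u,u)$, with $|x|,|y|\le K^6U$. By Lemma \ref{stable}, $\gamma'(m)-z$ maximises another of them over $|u|\le3U$ to within $8Kh$. Hence ${\cal B}_z$ occurs. By Lemma \ref{annulus} so does the event $A(T,\lfloor n/M^4\rfloor)$ for $\omega$, and this involves different lines. Summing over $z$, the probability is at most $K^CM^{8/3}(\delta^{1/10}+M^{1/2}\delta^{1/20})\le M^4\delta^{1/25}$.
\end{proof}

\section{Two copies of the geodesic}

Given $s\in[0,\infty]^n$, take an environment $\omega^*$, and obtain $\omega$ and $\omega'$ from it by two independent applications of \eqref{ou} with parameter $s/2$. The pair $(\omega,\omega')$ is distributed as $(\omega,\omega^s)$.

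Write $G-\EE G=\sum_{d\ne0}G_d$, where $G_d$ is the part of the Wiener chaos expansion that has degree $d_i$ in $B_i$. With the convention $\infty\cdot0=0$,
\begin{equation}\label{spec}
\Gamma(s):=\Cov\bigl(G(\omega),G(\omega')\bigr)=\Var\EE[G(\omega)\mid\omega^*]=\sum_{d\ne0}e^{-s\cdot d}\,\EE G_d^2 .
\end{equation}
The Malliavin derivative of $G$ with respect to $B_i$ is the indicator function of $[\gamma(i-1),\gamma(i)]$. Let $\mu_i(t)$ be the conditional probability, given $\omega^*$, that $t$ lies in this interval. The expected overlap of the two geodesics on line $i$ is $\Omega_i(s)=\EE\int\mu_i(t)^2dt$, and the usual commutation of the derivative with the Ornstein--Uhlenbeck semigroup gives
\begin{equation}\label{overlap}
e^{-s_i}\Omega_i(s)=\sum_dd_i\,e^{-s\cdot d}\,\EE G_d^2 .
\end{equation}
For a set of lines $I$, let $\Delta_I(s)$ be the part of the sum \eqref{spec} in which the restriction $d_I$ is not zero. It is the expected conditional variance of $\EE[G(\omega)\mid\omega^*]$ given the lines of $\omega^*$ outside $I$.

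Divide ${\mathbf R}$ into the {\em $r$-cells} $[kr^{2/3},(k+1)r^{2/3})$. Let $V_r(s,m)$ be the probability that $\gamma(m)$ and $\gamma'(m)$ lie in the same $r$-cell. Thus
\[
V_r(s,m)=\sum_k\EE p_k^2,
\]
where $p_k$ is the conditional probability, given $\omega^*$, that $\gamma(m)$ lies in the $k$th cell. By Jensen's inequality $\Gamma$, $\Omega_i$ and $V_r$ are non-increasing in $s$. If $\max(1,n/N)\le r'\le r$ and $|m-m'|\le r$, then Lemma \ref{straight} and $2p_kp_l\le p_k^2+p_l^2$ give, up to a negligible error,
\begin{equation}\label{move}
V_{r'}(s,m')\le K^6V_r(s,m).
\end{equation}
In sums over cells at level $m$ we may discard those further than $K^6n^{2/3}$ from $m$, since their total probability is negligible. At most $N^C$ cells then remain.

In this section and the next, $M_0$ is a large absolute constant and
\begin{equation}\label{M}
M_0\le M\le n^{1/3}/\log^{100}n,\qquad N=\min(n,M^{1000}).
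\end{equation}
Notice that $\log N$ is comparable to $\log M$.

\begin{proposition}\label{three}
Let $n/M^3\le r\le2n$, and let $I=(a,b]$ with $r/4\le b-a\le r$. For every $s$,
\begin{equation}\label{E1}
\Delta_I(s)\le\Lambda r^{2/3}V_r(s,a)+n^{2/3}M^{-20}.
\end{equation}
Suppose now that $s_i\le r^{-1/3}$ for $i\in I$. Then
\begin{equation}\label{E2}
V_r(s,a)\le\frac\Lambda r\sum_{i\in I}\Omega_i(s)+M^{-20}.
\end{equation}
Moreover let $I'=(a',b']\subset I$ have length at most $r'$, where $n/M^3\le r'\le r$. Put $L=\min(a'-a,b-b')$, and let $s'$ equal $\infty$ on $I\setminus I'$ and $s$ elsewhere. Then
\begin{equation}\label{E3}
V_{r'}(s',a')\le\Lambda(1+L/r')^{-2/3}V_r(s,a)+M^{-20}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of \eqref{E1}]
Put $w=r^{2/3}$. For $|k|w\le K^6n^{2/3}$, let the $k$th piece of $\omega^*$ consist of the increments of each line $i\in I$ over $[i+kw,i+(k+1)w]$. The remaining increments of these lines form one further piece. Resample the $k$th piece, keeping all other randomness fixed, and let $\omega^{(k)}$ be the resulting version of $\omega$.

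If $\gamma$ does not use this piece then $G(\omega)\le G(\omega^{(k)})$. It is likely that $\gamma$ can use it only on the event $D_k=\{|\gamma(a)-a-kw|\le K^6w\}$. In any case we can optimise $\gamma$ afresh between the levels $a$ and $b$, and so by Lemmas \ref{shape} and \ref{straight} it is likely that $G(\omega)-G(\omega^{(k)})\le K^4r^{1/3}$. By symmetry, it is likely that
\[
|G(\omega)-G(\omega^{(k)})|\le K^4r^{1/3}\bigl\{\one_{D_k}(\omega)+\one_{D_k}(\omega^{(k)})\bigr\}.
\]
It is also likely that resampling the further piece has no effect on $G$. Since $\|G-2n\|_4\le Cn^{1/3}$, the exceptional events contribute a negligible multiple of $n^{2/3}$ to the second moments. Up to such an error, the Efron--Stein inequality applied to $\EE[G(\omega)\mid\omega^*]$ gives
\[
\Delta_I(s)\le CK^8r^{2/3}\sum_k\EE\bigl[\PP(D_k\mid\omega^*)^2\bigr]\le K^Cr^{2/3}V_r(s,a).\qedhere
\]
\end{proof}

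\begin{proof}[Proof of \eqref{E2}]
Let $r_*=\lceil n/N\rceil$, $J=\lceil K\rceil$ and $\ell=\lfloor(b-a)/(2J+1)\rfloor$. Fix an integer $0\le i_0<\ell$ and put $m_j=a+i_0+(2j-1)\ell$ for $1\le j\le J$. The sets of lines $(m_j-\ell,m_j+\ell]$ are disjoint subsets of $I$.

Let $Z_{jk}$ be the set of $r_*$-cells whose left endpoint $z$ satisfies
\[
|z-kr^{2/3}-(m_j-a)|\le K^6r^{2/3}\quad\text{and}\quad\omega^*\in E(m_j,z;r_*,\ell).
\]
By Proposition \ref{multi}, $\EE|Z_{jk}|\le\Lambda$. These sets are independent for different $j$, so with probability at least $1-2^{-J}$ one of them has at most $2\Lambda$ elements.

It is likely that if $\gamma(a)$ lies in the $k$th $r$-cell then, for every $j$, $\gamma(m_j)$ lies in a cell of $Z_{jk}$. The sets $Z_{jk}$ are determined by $\omega^*$. Applying the Cauchy--Schwarz inequality to the smallest of them gives, up to an error of negligible expectation,
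\[
p_k^2\le4\Lambda\sum_{j=1}^J\ \sum_{Q\in Z_{jk}}\PP\bigl(\gamma(m_j)\in Q\mid\omega^*\bigr)^2 .
\]
Each pair $(j,Q)$ occurs for at most $3K^6$ values of $k$. Sum over $k$ and average over $i_0$. Up to a negligible error,
\begin{equation}\label{thin}
V_r(s,a)\le\frac\Lambda r\sum_{m=a+\ell}^{b-\ell}V_{r_*}(s,m).
\end{equation}

Let $k_0=\lceil\log^{40}n\rceil$. By \eqref{M}, both $k_0$ and $n/M^4$ are at most $\ell/2$. It remains to prove, for the levels $m$ in \eqref{thin}, that
\begin{equation}\label{micro}
V_{r_*}(s,m)\le\frac\Lambda{k_0}\sum_{i=m+1}^{m+k_0}\Omega_i(s)+CM^{-21}.
\end{equation}
By Lemma \ref{straight}, with $n$ in place of $N$, we may assume that $|\gamma(m+k)-\gamma(m)-k|\le k_0/3$ for $0\le k\le k_0$, and likewise for $\gamma'$.

If $N=n$ then $r_*=1$. Up to an error of negligible expectation, the conditional probability that $\gamma(m)\in[z,z+1)$ is then at most $\sum_{i=m+1}^{m+k_0}\int_z^{z+3k_0}\mu_i(t)dt$. Squaring, applying the Cauchy--Schwarz inequality and summing over integers $z$ gives \eqref{micro}, because $k_0\le K^C$ in this case.

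If $N<n$ then $N=M^{1000}$. Apply Proposition \ref{merge} with $\delta=(r_*/n)^{2/3}$. Outside an event of probability $CM^4N^{-1/40}=CM^{-21}$, if $\gamma(m)$ and $\gamma'(m)$ lie in the same $r_*$-cell then they are within $n^{-2/15}$ of each other. The geodesics are then within $k_0$ at each of the next $k_0$ levels. Apply the proposition again at those levels, with $\delta=k_0n^{-2/3}$. Outside an event of probability $CM^4n^{-1/40}\le CM^{-21}$, the geodesics are within $n^{-2/15}$ at all of them. Their overlap on these $k_0$ lines is then at least $k_0/2$, and \eqref{micro} follows.
\end{proof}

\begin{proof}[Proof of \eqref{E3}]
If $L\le2r'$ use monotonicity in $s$ and \eqref{move}. Otherwise let $p_k$ be the conditional probabilities that define $V_{r'}(s,a')$. Those defining $V_{r'}(s',a')$ are $\EE[p_k\mid{\cal F}]$, where ${\cal F}$ is generated by the lines of $\omega^*$ not in $I\setminus I'$.

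Let $E_k$ be the event $\omega^*\in E(a',kr'^{2/3};\lceil r'\rceil,L)$. It depends only on lines in $I\setminus I'$, so it is independent of ${\cal F}$. By Proposition \ref{multi}, $p_k-p_k\one_{E_k}$ has negligible expectation, and
\[
\EE[p_k\one_{E_k}\mid{\cal F}]^2\le\PP(E_k)\,\EE[p_k^2\mid{\cal F}]\le\Lambda(r'/L)^{2/3}\,\EE[p_k^2\mid{\cal F}].
\]
Take expectations, sum over $k$, and use \eqref{move}.
\end{proof}

\section{Renormalising the noise}

Let ${\cal P}_j$ be the partition of the lines into $2^j$ blocks with endpoints $\lfloor in2^{-j}\rfloor$. Put $r_j=2^{1-j}n$ and $\sigma_j=r_j^{-1/3}$, and let $j_0$ be the largest $j$ with $r_j\ge n/M^3$. Thus $M^3<2^{j_0}\le2M^3$. The partitions are nested, and for $j\le j_0$ the blocks of ${\cal P}_j$ have lengths between $r_j/4$ and $r_j$.

Fix $j\le j_0$, a block $I\in{\cal P}_j$, and any values $s_i\in[0,\infty]$ for $i\notin I$. Write $D=\sum_{i\in I}d_i$ and
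\[
\langle f\rangle=\sum_{d:\,d_I\ne0}f(d)\exp\Bigl\{-\sum_{i\notin I}s_id_i\Bigr\}\EE G_d^2 .
\]

\begin{lemma}\label{block}
There is $\Lambda_0=\exp\{C(\log\log M)^2\}\ge2$ such that
\[
\langle e^{-\sigma_jD}\rangle\le(1-1/\Lambda_0)\langle e^{-\sigma_jD/2}\rangle+n^{2/3}M^{-15}.
\]
If $j<j+g\le j_0$, and $\nu$ is the number of blocks $I'\in{\cal P}_{j+g}$ inside $I$ with $d_{I'}\ne0$, then
\[
\langle e^{-\sigma_jD}\one(\nu=1)\rangle\le\Lambda_02^{-g/3}\langle e^{-\sigma_jD/2}\rangle+n^{2/3}M^{-15}.
\]
\end{lemma}

\begin{proof}
Put $r=r_j$ and $\sigma=\sigma_j$, and extend $s$ by the value $\sigma$ on $I=(a,b]$. We omit the additive errors from Proposition \ref{three}, which total less than $n^{2/3}M^{-15}$. By \eqref{E2} and \eqref{overlap},
\begin{equation}\label{key}
r^{2/3}V_r(s,a)\le\Lambda\langle\sigma De^{-\sigma D}\rangle\le2\Lambda\langle e^{-\sigma D/2}-e^{-\sigma D}\rangle .
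\end{equation}
By \eqref{E1}, $\langle e^{-\sigma D}\rangle=\Delta_I(s)\le\Lambda r^{2/3}V_r(s,a)$. Combining these and rearranging gives the first inequality.

The left side of the second is $\sum_{I'}\Delta_{I'}(s')$, with $s'$ depending on $I'$ as in \eqref{E3}. Apply \eqref{E1} to $I'$, and then \eqref{E3}, with $r'=2^{-g}r$. The $k$th block from the nearer end of $I$ has $L\ge(k-1)r'/4$. So the sum is at most
\[
\Lambda\,r'^{2/3}\sum_{k=1}^{2^g}k^{-2/3}\,V_r(s,a)\le3\Lambda\,2^{-g/3}r^{2/3}V_r(s,a),
\]
and we conclude by \eqref{key}.
\end{proof}

The first inequality trades half of the noise for a small chance of resampling a block. The second shows that this chance grows when we pass to larger blocks. Together they give our main result.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that for all $n\ge1$ and $0\le s\le1$, with $\tau=sn^{1/3}$ and $\Theta=\exp\{C(\log\log(\tau+100))^4\}$,
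\[
\frac1{\Theta(1+\tau)}\le\rho_n(s)\le\frac\Theta{1+\tau},\qquad
\frac1{\Theta(1+\tau)^2}\le\theta_n(s)\le\frac\Theta{(1+\tau)^2}.
\]
\end{theorem}

\begin{proof}
For fixed $n$ both quantities are bounded below on $[0,1]$, so we may assume $n$ is large. We identify a number $s$ with the constant vector.

We begin with the upper bound on $\rho_n$. Let $M$ satisfy \eqref{M}. Let $\nu_j(d)$ be the number of $I\in{\cal P}_j$ with $d_I\ne0$, and for $0\le x\le1$ define
\[
\Phi_j(x)=\frac1{\Var G}\sum_{d\ne0}x^{\nu_j(d)}\,e^{-\sigma_j(d_1+\cdots+d_n)/2}\,\EE G_d^2 .
\]
This is increasing in $x$, and $\Phi_j(x)\le x$. We claim that
\begin{align}
\rho_n(Mn^{-1/3})&\le\Phi_{j_0}(1-1/\Lambda_0)+M^{-11},\label{start}\\
\Phi_j(x)&\le\Phi_{j-g}\bigl(x(x+\Lambda_02^{-g/3})\bigr)+M^{-11},\label{step}
\end{align}
the latter for $3\le g\le j\le j_0$ and $x+\Lambda_02^{-g/3}\le1$.

To see \eqref{start}, note that $\sigma_{j_0}\le Mn^{-1/3}$. In the sum \eqref{spec} for $\Gamma(\sigma_{j_0})$ the weight of $d$ is a product, over the blocks of ${\cal P}_{j_0}$, of factors $e^{-\sigma_{j_0}D}$. Replace these one at a time by $(1-1/\Lambda_0)^{\one(D>0)}e^{-\sigma_{j_0}D/2}$. Every factor, old or new, equals $1$ when $D=0$, and is a convex combination of functions $\exp\{-\sum_{i\in I}s_id_i\}$ with $s_i\in[0,\infty]$. So Lemma \ref{block}, averaged over the values of $s$ outside the current block, applies to each of the at most $2M^3$ replacements.

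For \eqref{step}, put $\sigma=\sigma_{j-g}$ and note that $\sigma_j/2\ge\sigma$. Argue in the same way with the blocks of ${\cal P}_{j-g}$, using the second inequality of the lemma and
\[
x^\nu e^{-\sigma D}\le x\one(\nu=1)e^{-\sigma D}+x^2e^{-\sigma D/2}\qquad\text{for }\nu\ge1 .
\]

Now start from $(j,x)=(j_0,1-1/\Lambda_0)$. Put
\[
\epsilon=\tfrac12\min(x,1-x),\qquad g=\lceil3\log_2(\Lambda_0/\epsilon)\rceil,
\]
and, as long as $g\le j$, use \eqref{step} to replace $(j,x)$ by $(j-g,x(x+\epsilon))$. While $x>1/2$, each step multiplies $1-x$ by at least $5/4$. After that, each step squares $3x/2$. So there are at most $C(\log\log M)^2$ steps. Each multiplies $x2^{-j/3}$ by at most $2\Lambda_0(x+\epsilon)/\epsilon\le4\Lambda_0^2$. At the end, therefore,
\[
x2^{-j/3}\le M^{-1}\exp\{C(\log\log M)^4\}\quad\text{and}\quad\epsilon\le\Lambda_02^{-j/3}.
\]
If $2^{j/3}\le2\Lambda_0^2$ then $\Phi_j(x)\le x\le2\Lambda_0^2x2^{-j/3}$. Otherwise $\epsilon<1/(2\Lambda_0)$, which forces $x=2\epsilon$, and one more use of \eqref{step}, with $g=j$, gives $\Phi_j(x)\le3\Lambda_0x2^{-j/3}+M^{-11}$. In both cases
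\[
\rho_n(Mn^{-1/3})\le M^{-1}\exp\{C(\log\log M)^4\}.
\]
This is the required bound when $\tau$ lies in the range \eqref{M}. For smaller $\tau$ it is trivial. For larger $\tau$ it follows by monotonicity, since powers of $\log n$ can then be absorbed in $\Theta$.

Summing \eqref{overlap} over $i$ and using $ye^{-y}\le e^{-y/2}$ gives $se^{-s}n\theta_n(s)\le\Gamma(s/2)$. Together with $\theta_n\le1$, this proves the upper bound on $\theta_n$.

For the lower bounds, let $M$ satisfy \eqref{M}, let $s\le Mn^{-1/3}$ and put $r=n/M^3$. By Lemma \ref{straight} it is likely that $\gamma(a)$ lies in one of $3K^5M^2$ fixed $r$-cells, and so
\[
V_r(s,a)\ge\sum_k(\EE p_k)^2\ge K^{-6}M^{-2}.
\]
Applying \eqref{E2} to $\lfloor M^3\rfloor$ disjoint blocks of length $\lfloor r\rfloor$ gives $\theta_n(s)\ge\Lambda^{-1}M^{-2}$. Take $M=\max(\tau,M_0)$ whenever \eqref{M} permits. For larger $\tau$ use instead
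\[
n\theta_n(s)\ge\sum_i\int\bigl(\EE\mu_i(t)\bigr)^2dt\ge n^{1/3}/\log^{11}n .
\]
This follows from the Cauchy--Schwarz inequality, because by Lemma \ref{straight} the functions $\EE\mu_i$ put total mass at least $n/2$ on the set $|t-i|\le2n^{2/3}\log^{10}n$. The lower bound on $\theta_n$ is thus proved, in fact for all $s\le3$. Finally \eqref{chat} gives
\[
\rho_n(s)\ge c(1+\tau)\,\theta_n(2s+n^{-1/3}),
\]
which is the lower bound on $\rho_n$.
\end{proof}

The theorem locates the spectrum of $G$. The Wiener chaoses of order at most $k$ carry a fraction at most $e\rho_n(1/k)$ of its variance. By \eqref{overlap} with $s=0$, those of order greater than $k$ carry a fraction at most $Cn^{1/3}/k$. So all but an arbitrarily small part of the variance comes from orders comparable to $n^{1/3}$.

The threshold is the same for the whole scaling limit. Index the lines by ${\mathbf Z}$, and for real $a<b$ define
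\[
{\cal L}_n(x,a;y,b)=n^{-1/3}\Bigl\{G\bigl(an+2xn^{2/3},\lfloor an\rfloor;\,bn+2yn^{2/3},\lfloor bn\rfloor\bigr)-2n(b-a)-2n^{2/3}(y-x)\Bigr\}.
\]
By Theorem 1.5 of \cite{dov}, ${\cal L}_n$ converges in law, uniformly on compact sets, to the directed landscape.

\begin{proposition}\label{land}
The pair $\bigl({\cal L}_n(\omega),{\cal L}_n(\omega^{s_n})\bigr)$ converges in law to a pair of independent directed landscapes if and only if $s_nn^{1/3}\to\infty$.
\end{proposition}

\begin{proof}
Necessity follows from the lower bound on $\rho_n$ and the uniform integrability supplied by \eqref{box}. For sufficiency, the pair is tight, so it is enough to consider a finite vector $\xi=(\xi_1,\ldots,\xi_k)$ of values of ${\cal L}_n$. Let $\xi^s$ be the same vector computed from $\omega^s$.

By Brownian scaling each $\xi_p$ is an affine function of a copy of \eqref{G} with a number of lines comparable to $n$. Theorem \ref{main} therefore gives $\Cov(\xi_p,\xi_p^{s_n})\to0$. The matrix $\Cov(\xi_p,\xi_q^{s_n})$ is the covariance matrix of $\EE[\xi\mid\omega^*]$, so all its entries tend to zero. Let $f$ and $g$ be smooth functions whose partial derivatives are bounded by $1$. With $\nabla$ denoting the Malliavin derivative,
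\[
\bigl|\Cov\bigl(f(\xi),g(\xi^s)\bigr)\bigr|=\Bigl|\int_s^\infty e^{-u}\,\EE\bigl\langle\nabla f(\xi)(\omega),\nabla g(\xi)(\omega^u)\bigr\rangle\,du\Bigr|\le\sum_{p,q}\Cov(\xi_p,\xi_q^s),
\]
by the chain rule, because each $\nabla\xi_p$ is non-negative. Hence in every subsequential limit the two vectors are independent.
\end{proof}

The argument does not decide whether $\Theta$ can be replaced by a constant, nor whether $\rho_n(\tau n^{-1/3})$ converges for fixed $\tau$.

\section{Proofs of the two regularity lemmas}

\begin{proof}[Proof of Lemma \ref{shape}]
By Brownian scaling, \eqref{box} applies around any pair $x<y$, on a square of side $v^2k^{2/3}/2$ and with error $uvk^{1/3}$. Classify the pairs by the values, up to a factor $2$, of
\[
\alpha=N+n^{-2/3}(|x-a|+|y-b|),\qquad\beta=r^{1/3}/(vk^{1/3}).
\]
Since $n/r\le N\le\alpha$, each class is covered by at most
\[
C\bigl(1+\alpha\beta^2(n/r)^{2/3}\bigr)^2\le C\alpha^4(1+\beta)^4
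\]
squares. It is empty unless $\beta\ge c/\alpha$, because $kv^2\le k+\alpha n^{2/3}$. On each square take $u=c(1+\beta)\log^2\alpha$. The sum of the resulting probabilities, over all squares and all dyadic values of $\alpha$ and $\beta$, is negligible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{straight}]
To an interval of levels $[a,b]$ of length $k$ associate the number $v\ge0$ with $kv^2=\gamma(b)-\gamma(a)$. Suppose $k\ge n/N$, and divide the interval into at most three parts, with lengths $k_j$ and associated numbers $v_j$. Passage times add along $\gamma$, and
\[
\sum_jk_j(v-v_j)^2=2v\Bigl(kv-\sum_jk_jv_j\Bigr).
\]
Apply Lemma \ref{shape}, with $r=k$, to the interval and to its parts, and let $K'$ be the largest logarithmic factor that occurs. The right side is at most $vK'\{4(1+v)k^{1/3}+\sum_j|v-v_j|k_j^{1/3}\}$. Absorbing the last sum into the left side,
\begin{equation}\label{split}
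\sum_jk_j(v-v_j)^2\le CK'^2(1+v)^2k^{1/3}.
\end{equation}

First divide $[0,n]$ at a fixed level $a$. Here $v=1$, and the left side of \eqref{split} is at least $(\gamma(a)-a)^2/(4n)$. So it is likely that $|\gamma(a)-a|\le CKn^{2/3}$, and from now on we may take $K'\le CK$.

Next fix an interval of length $k\ge\max(K^4,n/N)$. Join it to $[0,n]$ by a chain of $O(\log N)$ nested intervals, with lengths $k,2k,4k,\ldots$ and finally $n$. By \eqref{split}, passing from one of length $k'$ to the next smaller one changes $v$ by at most $CK(1+v)k'^{-1/3}$. Summing down the chain from $v=1$, we find that it is likely that $|v-1|\le CKk^{-1/3}$. An interval shorter than $K^4$ lies in one of length $\min(n,\lceil K^4\rceil)$, and $\gamma$ is non-decreasing. So for every fixed interval with $k\ge n/N$ it is likely that
\[
|\gamma(b)-\gamma(a)-k|\le CK^4k^{2/3}.
\]

Finally, for each $p\ge0$ with $2^p\le r$, apply this to the intervals $[a+i2^p,a+(i+1)2^p]$ contained in $[0,n]\cap[a-r,a+r]$, with $N$ replaced by $Nr2^{-p}$. The total probability of failure is negligible. Any $b$ with $|b-a|\le r$ is reached from $a$ using at most one interval of each length, and
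\[
\sum_{2^p\le r}C\log^8(Nr2^{-p})\,2^{2p/3}\le CK^4r^{2/3}\le K^5r^{2/3}.\qedhere
\]
\end{proof}

\end{document}
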